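\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\widetilde{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}

\title[Quantum ergodicity on covers of bordered surfaces]{Large covers of bordered surfaces and quantum ergodicity for arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact surface with boundary and negative Euler characteristic, carrying an arbitrary smooth metric and an arbitrary smooth real potential. We prove that the eigenfunctions of large expanding covers of $M$ are quantum ergodic near almost every energy in the spectrum of the universal cover. This applies to random covers and to congruence covers of prime level. There is no assumption on the curvature, on the size of the potential or on the Green function. The proof combines a nodal line argument below the spectrum with analytic continuation in the energy.
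\end{abstract}

\tableofcontents

\section{Introduction and main results}

Quantum ergodicity in the large volume regime is the principle that, on a large space with good expansion, most eigenfunctions of bounded energy are equidistributed. Anantharaman and Le Masson \cite{ALM} proved it for regular graphs. Anantharaman and Sabri \cite{AS} extended it to inhomogeneous tree-like graphs, under an assumption on the Green function of the limit. For manifolds it was obtained by Le Masson and Sahlsten \cite{LMS} on hyperbolic surfaces, and then on other locally symmetric spaces \cite{ABLM,BMMP}. The proofs for manifolds use harmonic analysis on the symmetric space, and they leave open the case where the metric or the potential is inhomogeneous. In this paper we solve this problem, at almost every energy, for covers of a surface with boundary.

Let $M$ be a compact connected smooth Riemannian surface with $\partial M\neq\emptyset$ and $\chi(M)<0$, for instance a planar billiard table with two obstacles. Let $P=\Delta+V$, where $\Delta\geq0$ is the Laplacian and $V\in C^\infty(M,\R)$, with either Dirichlet or Neumann boundary conditions. The group $\Gamma=\pi_1(M)$ is free on generators $s_1,\dots,s_r$, with $r\geq2$, and acts on the universal cover $\M$. A homomorphism $\phi_n:\Gamma\to\mathcal S_n$ defines a cover of degree $n$,
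$$M_n=\Gamma\backslash(\M\times[n]),\qquad [n]=\{1,\dots,n\}.$$
Let $(\psi_{j,n})$ be any orthonormal basis of eigenfunctions of the lifted operator $P_n$, with eigenvalues $\lambda_{j,n}$. We let $n\to\infty$, possibly along a subsequence, and make two assumptions.
\begin{itemize}
\item[(H1)] For every $\gamma\neq1$ we have $|\mathrm{Fix}(\phi_n(\gamma))|=o(n)$.
\item[(H2)] For every finite-dimensional unitary representation $W$ of $\Gamma$ there is $c>0$ such that, for all large $n$ and all $u\in\ell^2_0([n])\otimes W$,
$$\sum_{i=1}^r\|s_iu-u\|^2\geq c\|u\|^2.$$
\end{itemize}
Here $\ell^2_0$ denotes the functions of mean zero. Condition (H1) is Benjamini--Schramm convergence to $\M$, and (H2) is a spectral gap with unitary twists. Neither involves the metric or the potential. Both hold for uniformly random covers and for congruence covers of prime level, see \S\ref{examples}.

Let $H$ be the lift of $P$ to $L^2(\M)$, let $G(z)=(H-z)^{-1}$, and let $F$ be a fundamental domain. The density of states is the measure
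$$N(I)=\Tr(\one_F\one_I(H)\one_F).$$
We write its Lebesgue decomposition as $N=\varrho(\lambda)\,d\lambda+N_s$. For almost every $\lambda$, the operator $K_\lambda=\frac1\pi\mathrm{Im}\,G(\lambda+i0)$ has a smooth kernel, and $\varrho(\lambda)=\int_FK_\lambda(x,x)\,dx$. When $\varrho(\lambda)>0$, the function
$$w_\lambda(x)=K_\lambda(x,x)/\varrho(\lambda)$$
is a probability density on $M$. We will see in Proposition \ref{bands} that $\varrho>0$ almost everywhere on the spectrum $\sigma(H)$, and that $\sigma(H)$ is a union of bands with positive total length.

Given a probability density $w$ on $M$, which we lift to $M_n$, and an interval $I$, the quantum variance is
$$\V_n(I,w)=\sup_{a}\ \frac1n\sum_{\lambda_{j,n}\in I}\Big|\int_{M_n}a\,|\psi_{j,n}|^2-\frac1n\int_{M_n}a\,w\Big|^2.$$
The supremum runs over all measurable $a:M_n\to[-1,1]$. We also set $N_n(I)=\frac1n\#\{j:\lambda_{j,n}\in I\}$.

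\begin{thm}\label{main1}
There is a subset $\Sigma$ of full Lebesgue measure in $\sigma(H)$, depending only on $M$ and $P$, with the following property. For every sequence of covers satisfying (H1) and (H2) and every $\lambda\in\Sigma$, we have
$$\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \frac{\V_n([\lambda-\eta,\lambda+\eta],w_\lambda)}{N_n([\lambda-\eta,\lambda+\eta])}=0.$$
\end{thm}

For example, given any set of $\alpha n$ sheets of $M_n$, most eigenfunctions with energy near $\lambda$ put a mass close to $\alpha$ on it. Theorem \ref{main1} follows from an estimate in fixed windows.

\begin{thm}\label{main2}
Assume (H1) and (H2). For every compact interval $I$ and every probability density $w$ on $M$,
$$\limsup_{n\to\infty}\V_n(I,w)\leq4\int_I\|w_\lambda-w\|_{L^1(M)}^2\,\varrho(\lambda)\,d\lambda+4N_s(I).$$
\end{thm}

Let us compare these results with earlier work and state their limits.
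\begin{itemize}
\item Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{HLMSU} treat Schr\"odinger operators on large hyperbolic surfaces, with potentials that disappear in the local limit. Here the limit operator need not be close to a homogeneous one.
\item The results of \cite{AS} on graphs, of \cite{AISW} on quantum graphs and of Bordenave, Letrouit and Sabri \cite{BLS} on Schreier graphs make spectral assumptions on the limit. We make none.
\item An edge of a tree carries one wave in each direction. The surface $\M$ looks like a tree, but a cross-section carries infinitely many modes. These could split into families that never interact, which would give a conserved quantity other than the energy. This does happen on the product of $M$ with an interval. Our main task is to exclude it in dimension two.
\item We do not treat closed surfaces, and we do not prove that $N_s=0$. In particular we say nothing about possible flat bands. We also do not know whether (H2) can be replaced by the untwisted spectral gap.
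\end{itemize}

In \S2 we cut $\M$ along walls, define transfer operators between them, and describe the generalized eigenspaces of $H$. In \S3 we prove that certain matrix coefficients of the transfer operators do not vanish. This is done first below the spectrum, using nodal lines, and then at almost every real energy. In \S4 we let $n\to\infty$ and bound the variance by the norm of a random operator commuting with $H$. In \S5 we show that this operator is a function of $H$ on the absolutely continuous subspace, and deduce the theorems.

\section{Walls, bands and transfer operators}

\subsection{Walls}
Choose $r$ disjoint smooth arcs, orthogonal to $\partial M$ at their ends, that cut $M$ into a disc. We take for $F$ a lift of this disc. The lifts of the arcs are called \emph{walls}, and their dual graph is the Cayley tree $\mathcal T$ of $\Gamma$.

Edges of $\mathcal T$ are directed, and $\bar e$ is the reverse of $e$. The wall of $e$ cuts $\M$ into two simply connected \emph{half-surfaces}. We denote by $\M_e$ the one that $e$ points into. We write $e\prec e'$ if $\M_{e'}\subsetneq\M_e$.

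Fix disjoint compact collars $C_e=C_{\bar e}$ of the walls, and smooth functions $0\leq\chi_e\leq1$, all chosen $\Gamma$-equivariantly. We ask that $\chi_e=\one_{\M_e}$ outside a smaller collar, that $\chi_e+\chi_{\bar e}=1$, and that $\partial_\nu\chi_e=0$ on $\partial\M$. Then $\chi_e$ preserves the domain of $H$, and
$$D_e=[H,\chi_e]$$
is a first order differential operator supported in $C_e$, with $D_e^*=-D_e=D_{\bar e}$. We have
\begin{equation}\label{res}
\chi_eG(z)=G(z)\big(\chi_e+D_eG(z)\big).
\end{equation}

Let $\lambda_0=\min\sigma(H)\geq\min V$. For $e\prec e'$ and $z\in\C\setminus[\lambda_0,\infty)$, define the transfer operator
$$A_{e',e}(z)=D_{e'}G(z):L^2(C_e)\to L^2(C_{e'}).$$
It is compact and depends holomorphically on $z$. If $e\prec e'\prec e''$, then $\chi_{e'}$ equals $0$ on $C_e$ and $1$ near $C_{e''}$, so \eqref{res} gives
\begin{equation}\label{cocycle}
A_{e'',e}=A_{e'',e'}A_{e',e}.
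\end{equation}
A \emph{periodic pair} is a pair $(e,\gamma)$ with $e\prec\gamma e$. Its return operator is $T=\gamma^{-1}A_{\gamma e,e}$, acting on $L^2(C_e)$. By \eqref{cocycle}, $T^k=\gamma^{-k}A_{\gamma^ke,e}$.

\subsection{The density of states is positive}
We write $N(\lambda)=N((-\infty,\lambda])$. The null sets of $N$ are those of the spectral measure of $H$. The band structure below is known from Sunada \cite{Sunada}. Our proof uses the pair of representations from Connes' proof of the Pimsner--Voiculescu theorem on projections \cite[IV.5]{Connes}.

\begin{propo}\label{bands}
We have $\varrho>0$ almost everywhere on $\sigma(H)$. The set $\sigma(H)$ is a locally finite union of closed intervals, and the first one has positive length.
\end{propo}

\noindent{\it Proof.} Let $\rho_+$ be the representation of $\Gamma$ on $\ell^2$ of the vertices of $\mathcal T$. Fix a vertex $o$, and match every other vertex with the undirected edge that leads from it towards $o$. This transports the action on undirected edges to operators $\rho_-(\gamma)$ on the same space, with $\rho_-(\gamma)\delta_o=0$.

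The operator $\rho_+(\gamma)-\rho_-(\gamma)$ kills $\delta_v$ unless $v\in[o,\gamma^{-1}o]$. Its trace norm is therefore at most $2(|\gamma|+1)$. Since both actions are free, its trace is $1$ for $\gamma=1$ and $0$ otherwise.

The operator $e^{-H}$ is unitarily equivalent to $L_+=\sum_\gamma\rho_+(\gamma)\otimes L_\gamma$, with blocks $L_\gamma$ acting on $L^2(F)$. Gaussian bounds for the kernel of $e^{-H/2}$ show that the trace norms of these blocks decay faster than exponentially. Set $L_-=\sum_\gamma\rho_-(\gamma)\otimes L_\gamma$. Then $L_+-L_-$ is of trace class, and for $k\geq1$
$$\Tr(L_+^k-L_-^k)=\int e^{-k\lambda}\,dN(\lambda)=\int_0^\infty ks^{k-1}N(-\log s)\,ds.$$
So Krein's spectral shift function of this pair is $N(-\log s)$.

By the Birman--Krein theorem \cite[\S8.4]{Yafaev}, the spectral shift function of a trace class perturbation is an integer almost everywhere outside an essential support of the absolutely continuous spectrum. Hence $N(\lambda)\in\Z$ for almost every $\lambda$ with $\varrho(\lambda)=0$. Each set $\{N=k\}$ contains at most two points of $\sigma(H)$, which proves the first claim.

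It also follows that $N$ is an integer on each gap. So the intervals $\{k<N<k+1\}$ lie in $\sigma(H)$, which gives the band structure. Finally, if $\lambda_0$ were an eigenvalue it would be simple, and the modulus of its eigenfunction would be periodic and in $L^2$. This is impossible. Thus $N(\lambda_0)=0$, and $0<N<1$ just to the right of $\lambda_0$. $\square$

\subsection{Generalized eigenspaces}
Call $\lambda\in\R$ \emph{regular} if, for every compact $B\subset\M$, the operator $\one_BG(z)\one_B$ has non-tangential limits in norm at $\lambda\pm i0$. The resolvent sandwiched between two Hilbert--Schmidt operators has such limits almost everywhere \cite[\S6.1]{Yafaev}. Since $\one_BG(i)$ is Hilbert--Schmidt, the resolvent identity shows that almost every $\lambda$ is regular.

Fix a regular $\lambda$ and denote the limits by $G^\pm$. By elliptic regularity the convergence also holds from $L^2(B)$ to $H^2_{\rm loc}$. So $A_{e',e}(\lambda)=D_{e'}G^+$ is compact, is the non-tangential norm limit of $A_{e',e}(z)$, and satisfies \eqref{cocycle}.

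Let $L^2_c$ denote the compactly supported functions in $L^2(\M)$. Let $\HH_\lambda$ be the Hilbert space obtained from $L^2_c$ with the form
$$\langle K_\lambda f,h\rangle=\lim_{\epsilon\to0}\frac\epsilon\pi\langle G(\lambda\pm i\epsilon)f,G(\lambda\pm i\epsilon)h\rangle,$$
and let $E:L^2_c\to\HH_\lambda$ be the natural map. The group $\Gamma$ acts on $\HH_\lambda$ by a unitary representation $U$, and $E$ is equivariant. The adjoint $E^*$ is injective and $E^*E=K_\lambda$. Each $E^*v$ is a smooth solution of $(P-\lambda)u=0$ on $\M$ satisfying the boundary condition.

The formula
$$\langle\Omega_e^\pm Ef,Eh\rangle=\lim_{\epsilon\to0}\frac\epsilon\pi\langle\chi_eG(\lambda\pm i\epsilon)f,G(\lambda\pm i\epsilon)h\rangle$$
defines operators $0\leq\Omega_e^\pm\leq1$ on $\HH_\lambda$. Indeed, \eqref{res} shows that the limit exists and that
\begin{equation}\label{omega}
\Omega_e^\pm Ef=E(\chi_ef+D_eG^\pm f).
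\end{equation}
These operators select the waves that leave, or arrive, through $\M_e$. They play the role of the boundary realizations of Kuhn and Steger \cite{KS}. We have $\Omega^\pm_{ge}=U(g)\Omega^\pm_eU(g)^{-1}$ and, for every $k\geq1$,
\begin{equation}\label{sum}
\Omega_e^\pm+\Omega_{\bar e}^\pm=1,\qquad\Omega_e^\pm=\sum_{e'}\Omega_{e'}^\pm.
\end{equation}
The sum runs over the $(2r-1)^k$ edges $e'$ lying $k$ steps after $e$. The second identity holds because $\chi_e-\sum\chi_{e'}$ has compact support, so that its contribution is $O(\epsilon)$.

\begin{lem}\label{identities}
Set $J_e=ED_eE^*$. For $e\prec e'$ we have
$$2\pi i\,J_e=\Omega_e^+-\Omega_e^-,\qquad EA_{e',e}=\Omega_{e'}^+E\ \text{ on }L^2(C_e),$$
$$A_{e',e}D_eE^*=D_{e'}E^*\Omega_{\bar e}^-.$$
\end{lem}

\noindent{\it Proof.} The first two identities follow from \eqref{omega} and $G^+-G^-=2\pi iE^*E$. Taking adjoints in \eqref{omega} gives $E^*\Omega_e^-=\chi_eE^*-G^+D_eE^*$. Near $C_{e'}$ we have $\chi_e=1$, so there $G^+D_eE^*v=E^*\Omega^-_{\bar e}v$. Applying $D_{e'}$ gives the third identity. $\square$

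\section{Nodal lines and non-vanishing of matrix coefficients}

\subsection{Below the spectrum}
In this subsection $z<\min V$ is real, so that $P-z$ satisfies the maximum principle. All solutions satisfy the boundary condition on $\partial\M$. The next lemma is where the topology of the plane enters.

\begin{lem}\label{nodal}
Let $u\in H^1(\M_e)$ be a non-zero real solution of $(P-z)u=0$. There is $e'\succ e$ such that $u$ has no zero in the interior of $\M_{e'}$.
\end{lem}

\noindent{\it Proof.} In the interior, the zero set of $u$ is a locally finite graph with smooth edges and with no vertex of degree $0$ or $1$, see \cite{Cheng}. By unique continuation, the Cauchy data of $u$ are non-zero on a dense subset of $\partial\M\cap\M_e$. So we may move each wall inside $\M_e$, within its collar, so that it contains only finitely many zeros of $u$.

Let $O$ be the interior of a half-surface bounded by one of these moved walls. It is homeomorphic to the plane. Let $Z$ be the zero set of $u$ in $O$, and let $O'$ be a component of $O\setminus Z$. The closure of $O'$ contains a point of the wall where $u\neq0$. Otherwise we could test the equation against $u\one_{O'}$ and get
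$$\int_{O'}|\nabla u|^2+(V-z)u^2=0.$$
Hence $Z$ has no cycle, and $O\setminus Z$ has finitely many components.

A properly embedded forest without leaves and with at least $m$ ends cuts the plane into more than $m/2$ pieces. Therefore $Z$ is the union of a compact set and finitely many rays. Each ray meets each moved wall finitely often, so it eventually stays on one side of it.

Choose more disjoint half-surfaces in $\overline O$ than there are rays, which is possible because $r\geq2$. One of them contains the tail of no ray, so it meets $Z$ in a bounded set. A smaller half-surface misses $Z$. $\square$

\begin{lem}\label{positive}
Let $f,h\in L^2_c$, and let $e,e'$ be edges. Assume that $f=0$ and $G(z)f\not\equiv0$ on $\M_e$, and that $h=0$ and $G(z)h\not\equiv0$ on $\M_{\bar e'}$. Then there are edges $a\succ e$ and $b\prec e'$ such that
$$\langle G(z)f,gh\rangle\neq0\quad\text{for all }g\in\Gamma\text{ with }a\prec gb.$$
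\end{lem}

\noindent{\it Proof.} Set $u=G(z)f$ and $v=G(z)h$. Suppose first that $f,h$ are real, and that $u$ and $v$ are positive in the interiors of $\M_e$ and $\M_{\bar e'}$ respectively. We show that the pairing is positive.

Fix $a_0\succ e$ and $b\prec e'$. For $g$ with $a_0\prec gb$, set $O=g^{-1}\M_{a_0}$. This half-surface contains $\M_b$, which contains the support of $h$. Let $v_O\in H^1(O)$ solve $(P-z)v_O=h$ with Dirichlet condition on the wall of $O$.

For the quadratic form of $H-z$, the function $v_O$ is the orthogonal projection of $v$ onto the functions supported in $O$. So $v_O\to v$ in $H^1$ as the distance from $a_0$ to $gb$ tends to infinity. By elliptic regularity, the convergence is $C^1$ near the wall of $b$, up to $\partial\M$. Hopf's lemma shows that on this wall $v\geq c>0$ in the Neumann case, and $v\geq c\,\mathrm{dist}(\cdot,\partial\M)$ in the Dirichlet case.

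Thus, when $gb$ is far enough from $a_0$, the function $v_O$ is positive at interior points of the wall of $b$. By the maximum principle it is positive in the interior of $O\cap\M_{\bar b}$. Its inward normal derivative on the wall of $O$ is then positive, and Green's formula gives
$$\langle u,gh\rangle=\int_O(g^{-1}u)\,h=\int_{\text{wall of }O}(g^{-1}u)\,\partial_{\rm in}v_O>0.$$
It suffices to take $a\succ a_0$ far from $a_0$.

In general, apply Lemma \ref{nodal} successively to those functions $\mathrm{Re}(e^{i\theta}u)$, $\theta\in\frac\pi8\Z$, that do not vanish identically on $\M_e$. In the interior of a smaller half-surface, $u$ has no zero and takes its values in a sector of opening $\pi/8$. After multiplying $f$ by a constant, we can write $f=e^{i\pi/6}f_1+e^{-i\pi/6}f_2$, with $f_1,f_2$ real and $G(z)f_1,G(z)f_2$ positive there. Do the same for $h$.

By the first case, for suitable $a$ and $b$ the pairing is a sum of four non-zero terms with arguments in $[-\pi/3,\pi/3]$. Such a sum is not zero. $\square$

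\subsection{Continuation to the spectrum}
Call a set $\Theta\subset\Gamma$ \emph{ample} if for all edges $a,b$ there is $g\in\Theta$ with $a\prec gb$. The group $\Gamma$ itself is ample.

Given periodic pairs $(e_1,\gamma_1)$ and $(e_2,\gamma_2)$, we denote their return operators by $T_1$ and $T_2$. When $e_1\prec ge_2$ we set
$$B_g=g^{-1}A_{ge_2,e_1}:L^2(C_{e_1})\to L^2(C_{e_2}).$$
From now on, an \emph{eigenvector} of a return operator or of its adjoint always has a non-zero eigenvalue.

\begin{propo}\label{nonvanishing}
Let $\Theta$ be ample. Almost every regular $\lambda$ has the following property. For any two periodic pairs, any eigenvector $f$ of $T_1(\lambda)$ and any eigenvector $\varphi$ of $T_2(\lambda)^*$, there is $g\in\Theta$ with $e_1\prec ge_2$ and $\langle B_g(\lambda)f,\varphi\rangle\neq0$.
\end{propo}

\noindent{\it Proof.} There are countably many periodic pairs, so we fix two of them. Let $\Theta'=\{g\in\Theta:e_1\prec ge_2\}$. Call a triple $(z,\mu_1,\mu_2)$ with $\mu_1\mu_2\neq0$ \emph{bad} if there are a vector $f\neq0$ and a continuous linear functional $\ell\neq0$ such that
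$$T_1(z)f=\mu_1f,\qquad\ell\circ T_2(z)=\mu_2\ell,\qquad\ell(B_g(z)f)=0\quad(g\in\Theta').$$

\smallskip
\emph{Step 1: no bad triple has $z<\min V$.} Write $\ell=\langle\cdot,\varphi\rangle$ and set $h=D_{e_2}^*\varphi$. The equation for $\ell$ says that $G(z)\gamma_2h=\bar\mu_2\varphi$ on $C_{e_2}$. So $\varphi$ is smooth, $h\in L^2_c$, and $G(z)h\not\equiv0$ on $\gamma_2^{-1}C_{e_2}$. Likewise $G(z)f\not\equiv0$ on $\gamma_1C_{e_1}$.

By unique continuation, Lemma \ref{positive} applies with $e=\gamma_1e_1$ and $e'=\gamma_2^{-1}e_2$. Since $\Theta$ is ample, we get $g\in\Theta'$ with
$$\ell(B_gf)=\langle G(z)f,gh\rangle\neq0.$$

\smallskip
\emph{Step 2: local equations.} A \emph{chart} consists of a ball $\mathcal U$ of pairs of compact operators and two closed discs in $\C\setminus\{0\}$. We require that the boundary circles avoid the respective spectra throughout $\mathcal U$. We also take $\mathcal U$ so small that the ranges of the two Riesz projections can be trivialized holomorphically. The compact operators form a separable space, so countably many charts cover all choices of $(T_1,T_2,\mu_1,\mu_2)$.

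In a chart, $f$ and $\ell$ range over two finite-dimensional projective spaces. The conditions on them are polynomial, with coefficients holomorphic in $T_1$, $T_2$ and the $B_g$. This has two consequences.
\begin{itemize}
\item[(a)] By Remmert's proper mapping theorem, the bad triples form a closed analytic subset $\mathcal B$ of $(\C\setminus[\lambda_0,\infty))\times(\C\setminus\{0\})^2$.
\item[(b)] By projective elimination and compactness, the existence of a bad triple with $\mu_1,\mu_2$ in the two discs is equivalent to the vanishing of countably many functions. Each is holomorphic in $(T_1,T_2)\in\mathcal U$ and in finitely many $B_g$.
\end{itemize}

\smallskip
\emph{Step 3: $\mathcal B$ is countable.} The fibres of $\mathcal B$ over $z$ are discrete, so $\dim\mathcal B\leq1$. Let $\mathcal B_1$ be the union of its one-dimensional components, and set
$$p(z)=\sup\{\log|\mu_1\mu_2|:(z,\mu_1,\mu_2)\in\mathcal B_1\},\qquad\sup\emptyset=-\infty.$$
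Fix $c\in\R$. Since $|\mu_i|\leq\|T_i(z)\|$, the part of $\mathcal B_1$ where $\log|\mu_1\mu_2|\geq c$ is proper over the $z$-plane. Near a given $z$ it lies in finitely many germs of $\mathcal B_1$, each a finite branched cover of a disc. Hence $\max(p,c)$ is subharmonic.

Letting $c\to-\infty$, we see that $p$ is subharmonic or identically $-\infty$. By Step 1 it equals $-\infty$ on a real segment, which is not a polar set. So $p\equiv-\infty$ and $\mathcal B_1=\emptyset$.

\smallskip
\emph{Step 4: boundary values.} By (b), the set of regular $\lambda$ that belong to a bad triple is measurable. Suppose it has positive measure. Then there are a chart and a compact set $\Lambda$ of positive measure such that every $\lambda\in\Lambda$ has a bad triple in this chart. We may also assume that $(T_1(z),T_2(z))\in\mathcal U$ on all truncated cones in the upper half-plane with vertex in $\Lambda$ and with a fixed height and opening.

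After shrinking $\Lambda$, the union of these cones is a connected Lipschitz domain. The functions in (b) are holomorphic there, and have non-tangential limit $0$ almost everywhere on $\Lambda$. By the Lusin--Privalov uniqueness theorem \cite[Chapter III]{Koosis}, they vanish identically. Every point of the domain then belongs to a bad triple, which contradicts Step 3. $\square$

\section{Fixed points and the large $n$ limit}\label{limit}

Fix $I$ and $w$ as in Theorem \ref{main2}. Choose a subsequence and observables $a_n$ along which $\limsup\V_n(I,w)$ is attained. Set
$$b_n=a_n-\frac1n\int_{M_n}a_nw,\qquad b_n^{(i)}=b_n(\cdot,i)\in L^\infty(\M).$$
Let $X$ be the set of real $b\in L^\infty(\M)$ with $|b|\leq2$, with the weak-$*$ topology. It is a compact metrizable $\Gamma$-space, and $i\mapsto b_n^{(i)}$ is equivariant. After a further extraction, the law of $b_n^{(i)}$ for uniform $i\in[n]$ converges to an invariant probability measure on $X$. We denote its expectation by $\E$. By construction,
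\begin{equation}\label{meanzero}
\int_F\E[b]\,w=0.
\end{equation}

Let $\mathcal M$ be the algebra of bounded measurable families $Y=(Y_b)_{b\in X}$ of operators on $L^2(\M)$ such that $Y_{gb}=gY_bg^{-1}$. It carries the usual semifinite trace $\tau(Y)=\E\,\Tr(\one_FY_b\one_F)$, and
$$\|Y\|_2^2=\tau(Y^*Y)=\E\sum_{g\in\Gamma}\|\one_{gF}Y_b\one_F\|_{\rm HS}^2.$$
Multiplication by $b$ and bounded functions of $H$ belong to $\mathcal M$.

The element $Y=\one_I(H)\,b\,\one_I(H)$ has $\|Y\|_2<\infty$. By the mean ergodic theorem, the limit
$$Q=\lim_{t\to\infty}\frac1t\int_0^te^{isH}Ye^{-isH}\,ds$$
exists for the norm $\|\cdot\|_2$. It is a self-adjoint element of $\mathcal M$ that commutes with $H$, with $\|Q\|\leq2$ and $Q=Q\one_I(H)$.

\begin{propo}\label{reduction}
We have $\limsup_n\V_n(I,w)\leq\|Q\|_2^2$.
\end{propo}

\noindent{\it Proof.} Consider the measures on $\R^2$
$$m_n=\frac1n\sum_{j,k}|\langle b_n\psi_{j,n},\psi_{k,n}\rangle|^2\,\delta_{(\lambda_{j,n},\lambda_{k,n})}.$$
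Let $p_t$ be the heat kernel of $H$. For $s,t>0$, unfolding the trace shows that the Laplace transform $\frac1n\Tr(b_ne^{-sP_n}b_ne^{-tP_n})$ of $m_n$ equals
$$\sum_{\gamma\in\Gamma}\ \frac1n\sum_{i\in\mathrm{Fix}(\phi_n(\gamma))}\int_F\int_{\M}b_n^{(i)}(x)\,p_s(x,y)\,b_n^{(i)}(y)\,p_t(y,\gamma x)\,dy\,dx.$$
Fixed points enter here as they do in the trace formula for covers, see \cite[\S2]{Naud}.

The term indexed by $\gamma$ is bounded by
$$\frac{4|\mathrm{Fix}(\phi_n(\gamma))|}{n}\int_Fp_{s+t}(x,\gamma x)\,dx,$$
and these integrals add up to $\Tr\,e^{-(s+t)P}<\infty$. By (H1), only $\gamma=1$ contributes in the limit. That term is the average over $i$ of a weak-$*$ continuous function of $b_n^{(i)}$, so it converges to $\tau(be^{-sH}be^{-tH})$.

Hence $m_n$ converges vaguely to the measure $m$ defined by $m(S\times S')=\tau(b\one_S(H)b\one_{S'}(H))$. Let $\mathcal D=\{(\lambda,\lambda):\lambda\in I\}$. The variance of $a_n$ is at most $m_n(\mathcal D)$. Since $\mathcal D$ is compact,
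$$\limsup_nm_n(\mathcal D)\leq m(\mathcal D)=\|Q\|_2^2.\qquad\square$$

\medskip
The group $\Gamma$ acts on the space $L^2_0(X)$ of functions of mean zero by $(g\xi)(b)=\xi(g^{-1}b)$. The next lemma is the only place where we use (H2).

\begin{lem}\label{mixing}
There is a sequence $(g_m)$ in $\Gamma$, all of whose tails are ample, such that $\langle g_m\xi,\xi'\rangle\to0$ for all $\xi,\xi'\in L^2_0(X)$.
\end{lem}

\noindent{\it Proof.} Suppose that $L^2_0(X)$ has a non-zero finite-dimensional subrepresentation. Then there is a non-zero equivariant $u\in L^2(X;W)$ of mean zero, for some finite-dimensional unitary representation $W$. Approximate $u$ in $L^2$ by a continuous function $u'$. The vectors $i\mapsto u'(b_n^{(i)})$, with their means subtracted, then violate (H2).

So there is no such subrepresentation. Equivalently \cite{BR}, for every finite set of vectors in $L^2_0(X)$ there is $g\in\Gamma$ that makes all their matrix coefficients as small as we like.

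Let $[s]$ be the half-tree of reduced words that begin with the letter $s\in\{s_i^{\pm1}\}$. Any half-tree can be translated into any $[s]$. Given edges $e,e'$, choose for each letter $s$ two elements $p_s,q_s\in\Gamma$. We ask that $p_s^{-1}$ sends the half-tree behind $e$ into $[s]$, and that $q_s$ sends the half-tree ahead of $e'$ into $[s]$.

For every $g$ there are letters $s,t$ with $g[t]$ disjoint from $[s]\cup\{1\}$, and then $e\prec p_sgq_te'$. Apply the previous statement to the vectors $q_t\xi$ and $p_s^{-1}\xi$, with $\xi$ in a given finite set. We obtain an element $g'=p_sgq_t$ with $e\prec g'e'$ and with small matrix coefficients on that set. To conclude, list the pairs $(e,e')$ so that each appears infinitely often, and use the separability of $L^2_0(X)$. $\square$

\section{Proof of the main theorems}

\subsection{Conserved quantities commute with the directions at infinity}
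Since $Q_b$ commutes with $H$, the limit
$$\langle Q_\lambda(b)Ef,Eh\rangle=\lim_{\epsilon\to0}\frac\epsilon\pi\langle Q_bG(\lambda\pm i\epsilon)f,G(\lambda\pm i\epsilon)h\rangle$$
is the density of the absolutely continuous part of the measure $S\mapsto\langle Q_b\one_S(H)f,h\rangle$. For almost every $(\lambda,b)$ it exists for $f,h$ in a countable dense set. By the Cauchy--Schwarz inequality it then exists for all $f,h\in L^2_c$. It is unchanged if $f,h$ are replaced by families converging to them in $L^2$, with supports in a fixed compact set.

This defines self-adjoint operators $Q_\lambda(b)$ on $\HH_\lambda$, of norm at most $2$, with
\begin{equation}\label{equiv}
Q_\lambda(gb)=U(g)Q_\lambda(b)U(g)^{-1}.
\end{equation}

\begin{lem}\label{commute}
For almost every $(\lambda,b)$, the operator $Q_\lambda(b)$ commutes with all the $\Omega_e^\pm$.
\end{lem}

\noindent{\it Proof.} Fix $f,h\in L^2_c$ and write $G=G(\lambda\pm i\epsilon)$. By \eqref{res} and \eqref{omega},
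$$\kappa(\lambda,b):=\langle[Q_\lambda(b),\Omega_e^\pm]Ef,Eh\rangle=\lim_{\epsilon\to0}\frac\epsilon\pi\langle[Q_b,\chi_e]Gf,Gh\rangle.$$
Write $Q=Q'+Q''$, where $Q'$ keeps the blocks $\one_{gF}Q\one_{g'F}$ with $|g^{-1}g'|\leq R$. The commutator $[Q'_b,\chi_e]$ is bounded and compactly supported, so it contributes $O(\epsilon)$ at a regular $\lambda$. Thus
$$|\kappa|\leq\liminf_{\epsilon\to0}\frac\epsilon\pi\big(\|Gf\|\,\|Q''_bGh\|+\|Q''_bGf\|\,\|Gh\|\big).$$
We have $\frac\epsilon\pi\int\|Gf\|^2d\lambda=\|f\|^2$. By Plancherel's formula,
$$\frac\epsilon\pi\,\E\int\|Q''_bGf\|^2\,d\lambda=2\epsilon\int_0^\infty e^{-2\epsilon t}\,\E\|Q''_be^{\mp itH}f\|^2\,dt\leq C_f\|Q''\|_2^2.$$
The last bound holds because $f$ is supported in finitely many translates of $F$, and $\|Q''e^{\mp itH}\|_2=\|Q''\|_2$.

Fatou's lemma and the Cauchy--Schwarz inequality give $\E\int|\kappa|\,d\lambda\leq C_{f,h}\|Q''\|_2$. The right side tends to $0$ as $R\to\infty$. $\square$

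\subsection{Irreducibility}
We use the Berger--Wang formula for compact operators, due to Shulman and Turovskii \cite{ST}, in the following form. \emph{If all products of a finite family of compact operators have spectral radius zero, then the largest norm of a product of length $k$ is $O(\delta^k)$ for every $\delta>0$.}

Let $\lambda$ be regular. Call a closed subspace $\HH'\subset\HH_\lambda$ \emph{stable} if it is invariant under $U(\Gamma)$ and all the $\Omega_e^\pm$. For such a subspace, define two closed subspaces of $L^2(C_e)$:
$$\mathcal I_e(\HH')=\overline{D_eE^*\HH'},\qquad\mathcal O_e(\HH')=\overline{\one_{C_e}E^*\HH'}.$$
By Lemma \ref{identities}, $A_{e',e}$ maps $\mathcal I_e$ into $\mathcal I_{e'}$, and $A_{e',e}^*$ maps $\mathcal O_{e'}$ into $\mathcal O_e$.

\begin{lem}\label{eigen}
Let $\HH'\neq0$ be stable. For some periodic pair $(e_1,\gamma_1)$, the operator $T_1$ has an eigenvector in $\mathcal I_{e_1}(\HH')$. For some periodic pair $(e_2,\gamma_2)$, the operator $T_2^*$ has an eigenvector in $\mathcal O_{e_2}(\HH')$.
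\end{lem}

\noindent{\it Proof.} The map $\one_{C_e}E^*$ is injective by unique continuation. So is $D_eE^*$: if $u$ is a solution with $D_eu=0$, then $\chi_eu$ is a solution that vanishes on an open set, and so $u=0$.

Take $v\neq0$ in $\HH'$. By \eqref{sum} there is an edge $e'$ with $\Omega^-_{\bar e'}v\neq0$. Summing over the edges $e$ that lie $k$ steps before $e'$, we get
$$\sum_eA_{e',e}D_eE^*v=D_{e'}E^*\Omega^-_{\bar e'}v\neq0.$$
The right side does not depend on $k$, and the norms $\|D_eE^*\|$ are bounded by equivariance. So for each $k$, one of these operators $A_{e',e}$ has norm at least $c(2r-1)^{-k}$ on $\mathcal I_e$.

There are $2r$ edges modulo $\Gamma$. The one-step transfer operators form a finite family of compact operators on the direct sum of the corresponding spaces $\mathcal I_e$. By the Berger--Wang formula, some product has a non-zero eigenvalue. This product must map one summand to itself, so it is a return operator.

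The second claim is proved in the same way. Choose $e$ with $\Omega_e^+v\neq0$, and sum over the edges $e'$ that lie $k$ steps after $e$:
$$\sum_{e'}A_{e',e}^*\one_{C_{e'}}E^*v=\one_{C_e}E^*\Omega_e^+v\neq0.\qquad\square$$

\begin{propo}\label{schur}
For almost every $\lambda$, every bounded self-adjoint operator on $\HH_\lambda$ that commutes with $U(\Gamma)$ and all the $\Omega_e^\pm$ is a scalar.
\end{propo}

\noindent{\it Proof.} Take $\lambda$ as in Proposition \ref{nonvanishing}, with $\Theta=\Gamma$. A non-scalar operator would give two orthogonal non-zero stable subspaces $\HH^1,\HH^2$. By Lemma \ref{identities}, $J_e$ preserves both. So for $v_i\in\HH^i$,
$$\langle D_eE^*v_1,E^*v_2\rangle=\langle J_ev_1,v_2\rangle=0.$$
This means that $\mathcal I_e(\HH^1)\perp\mathcal O_e(\HH^2)$.

Lemma \ref{eigen} gives eigenvectors $f\in\mathcal I_{e_1}(\HH^1)$ and $\varphi\in\mathcal O_{e_2}(\HH^2)$. For every $g$ with $e_1\prec ge_2$ we have $B_gf\in\mathcal I_{e_2}(\HH^1)$, and so $\langle B_gf,\varphi\rangle=0$. This contradicts Proposition \ref{nonvanishing}. $\square$

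\subsection{Removing the randomness}

\begin{propo}\label{scalar}
For almost every $\lambda$ there is a real number $c(\lambda)$ such that $Q_\lambda(b)=c(\lambda)\mathrm{Id}$ almost surely.
\end{propo}

\noindent{\it Proof.} Fix $\lambda$ with $\HH_\lambda\neq0$ for which Lemma \ref{commute} and Proposition \ref{schur} hold. Assume also that Proposition \ref{nonvanishing} holds at $\lambda$ for every tail of the sequence $(g_m)$ of Lemma \ref{mixing}.

By \eqref{equiv} and Proposition \ref{schur}, $\E[Q_\lambda]$ is a scalar $c(\lambda)$. Set $q(b)=Q_\lambda(b)-c(\lambda)$. For the same reason, $\E[q^2]$ is a scalar $\beta\geq0$. We must show that $\beta=0$.

\smallskip
\emph{Step 1: finite-dimensional invariant subspaces.} Let $(e,\gamma)$ be a periodic pair and let $\rho>0$. Restrict $T$ to $\mathcal I_e=\mathcal I_e(\HH_\lambda)$, and let $R$ be its Riesz projection for the eigenvalues of modulus at least $\rho$. The space
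$$\mathcal Y=ER\,\mathcal I_e\subset\HH_\lambda$$
is finite-dimensional. We claim that $q(b)$ preserves it almost surely.

For $k\geq1$, Lemma \ref{identities} gives
$$\Phi_k:=ET^kD_eE^*=U(\gamma)^{-k}\,\Omega^+_{\gamma^ke}\,J_e.$$
We first check that
\begin{equation}\label{decay}
\mathcal Y^\perp=\{v:\limsup_k\|\Phi_k^*v\|^{1/k}<\rho\}.
\end{equation}
If $v\perp\mathcal Y$, only $T^k(1-R)$ contributes to $\Phi_k^*v$, which gives one inclusion. Conversely, suppose that $v$ lies in the right side. For every $v'$, the function $\zeta\mapsto\langle E(\zeta-T)^{-1}D_eE^*v',v\rangle$ then has no pole in $|\zeta|\geq\rho$. The sum of its residues there is $\langle ERD_eE^*v',v\rangle$, which therefore vanishes. Since $D_eE^*\HH_\lambda$ is dense in $\mathcal I_e$, we get $v\perp\mathcal Y$.

By \eqref{equiv} and Lemma \ref{commute}, we have $\Phi_k^*q(b)=q(\gamma^kb)\Phi_k^*$. So $q(b)$ preserves the right side of \eqref{decay}. Being self-adjoint, it preserves $\mathcal Y$.

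Let $\mathcal V\subset L^2_0(X)$ be the finite-dimensional span of the matrix entries of $q|_{\mathcal Y}$. The operator $S=U(\gamma)^{-1}\Omega^+_{\gamma e}$ satisfies $SE=ET$, so it maps $\mathcal Y$ bijectively onto itself. It also satisfies $q(\gamma^{-1}b)S=Sq(b)$. Hence
\begin{equation}\label{Vinv}
\gamma\mathcal V=\mathcal V.
\end{equation}

\smallskip
\emph{Step 2: non-zero intertwiners.} Apply Lemma \ref{eigen} to $\HH_\lambda$. We get eigenvectors $f\in\mathcal I_{e_1}$ of $T_1$ and $\varphi\in\mathcal O_{e_2}$ of $T_2^*$. For $i=1,2$, apply Step 1 to $(e_i,\gamma_i)$, with $\rho$ equal to the modulus of the corresponding eigenvalue. This gives $R_i$, $\mathcal Y_i$ and $\mathcal V_i$. Let $\Pi_i$ be the orthogonal projection onto $\mathcal Y_i$. Note that $Ef\in\mathcal Y_1$.

By Proposition \ref{nonvanishing}, there are arbitrarily large $m$ such that $g=g_m$ satisfies $e_1\prec ge_2$ and
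$$\langle R_2B_gf,\varphi\rangle=\langle B_gf,\varphi\rangle\neq0.$$
The vector $\varphi\in\mathcal O_{e_2}$ is orthogonal to the kernel of $E$ in $L^2(C_{e_2})$. So $ER_2B_gf$ is a non-zero vector of $\mathcal Y_2$.

Since $T_2$ is compact, Runge's theorem shows that $R_2$ is a norm limit of polynomials in $T_2$. Hence $\Pi_2ET_2^kB_gf\neq0$ for some $k\geq0$. Set $g'=g\gamma_2^k$. By \eqref{cocycle} and Lemma \ref{identities},
$$ET_2^kB_gf=U(g')^{-1}\Omega^+_{g'e_2}Ef.$$
The operator $L=\Pi_2U(g')^{-1}\Omega^+_{g'e_2}\Pi_1$ is therefore non-zero. Almost surely it satisfies $Lq(b)=q(g'^{-1}b)L$.

\smallskip
\emph{Step 3: decorrelation.} The last identity gives
$$\beta\,\|L\|_{\rm HS}^2=\E\,\Tr\big(Lq(b)^2L^*\big)=\E\,\Tr\big(q(g'^{-1}b)\,L\,q(b)\,L^*\big).$$
The entries of $q(b)|_{\mathcal Y_1}$ lie in $\mathcal V_1$. Those of $q(g'^{-1}b)|_{\mathcal Y_2}$ lie in $g'\mathcal V_2$, which equals $g_m\mathcal V_2$ by \eqref{Vinv}. In orthonormal bases, all these entries are bounded by $4$. Dividing by $\|L\|_{\rm HS}^2$, we obtain
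$$\beta\leq C\sup\{|\langle g_m\xi_2,\xi_1\rangle|:\xi_i\in\mathcal V_i,\ \|\xi_i\|\leq1\},$$
where $C$ depends only on $\dim\mathcal Y_1$ and $\dim\mathcal Y_2$. By Lemma \ref{mixing}, the right side tends to $0$ as $m\to\infty$. $\square$

\subsection{End of the proofs}
Proposition \ref{scalar} says that $Q=c(H)$ on the absolutely continuous subspace of $H$. By the definition of $Q$, we have $\tau(Q\one_S(H))=\tau(b\one_S(H))$ for every Borel set $S\subset I$. Take sets with $N_s(S)=0$ and use \eqref{meanzero}. For almost every $\lambda\in I$ with $\varrho(\lambda)>0$, we get
$$c(\lambda)=\int_F\E[b]\,w_\lambda=\int_F\E[b]\,(w_\lambda-w).$$
Thus $|c(\lambda)|\leq2\|w_\lambda-w\|_{L^1}$. On the singular subspace we only use $\|Q\|\leq2$. This gives
$$\|Q\|_2^2\leq4\int_I\|w_\lambda-w\|_{L^1}^2\,\varrho(\lambda)\,d\lambda+4N_s(I),$$
and Theorem \ref{main2} follows from Proposition \ref{reduction}.

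Now write $I_\eta=[\lambda-\eta,\lambda+\eta]$. Let $\Sigma$ be the set of Lebesgue points $\lambda\in\sigma(H)$ of $\varrho$ at which $\varrho(\lambda)>0$, $w_\lambda$ is defined, and
$$N_s(I_\eta)+\int_{I_\eta}\|w_\mu-w_\lambda\|_{L^1}^2\,\varrho(\mu)\,d\mu=o(\eta).$$
This set depends only on $M$ and $P$. It has full measure in $\sigma(H)$, by Proposition \ref{bands} and Lebesgue's differentiation theorem with values in $L^1(M)$.

For $\lambda\in\Sigma$, Theorem \ref{main2} gives $\limsup_n\V_n(I_\eta,w_\lambda)=o(\eta)$. The computation in Proposition \ref{reduction}, with $b_n=1$, shows that $N_n\to N$ vaguely. So $\liminf_nN_n(I_\eta)\geq\varrho(\lambda)\eta$ for small $\eta$. This proves Theorem \ref{main1}. $\square$

\subsection{Covers that satisfy the hypotheses}\label{examples}
Let first $\phi_n$ be uniformly distributed in $\mathrm{Hom}(\Gamma,\mathcal S_n)$. By Nica \cite{Nica}, $|\mathrm{Fix}(\phi_n(\gamma))|/n\to0$ in probability for $\gamma\neq1$. By Bordenave and Collins \cite{BC}, the representations $\ell^2_0([n])$ converge strongly, in probability, to the regular representation.

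Every subsequence therefore has a further subsequence along which both statements hold almost surely. Along it, Fell's absorption principle shows that for every $W$ the norm of $\sum_i(s_i+s_i^{-1})$ on $\ell^2_0([n])\otimes W$ tends to $2\sqrt{2r-1}<2r$. This gives (H2). So the bound of Theorem \ref{main2}, and with it Theorem \ref{main1}, holds in probability for random covers.

Next, embed $\Gamma$ in $\mathrm{SL}_2(\Z)$ and let it act on $\mathrm{SL}_2(\mathbb F_p)$ or on $\mathbb P^1(\mathbb F_p)$, with $p\to\infty$ prime. Condition (H1) is clear. By Bourgain and Gamburd \cite{BG}, the Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ for these generators are expanders when $p$ is large.

Suppose that $u\in\ell^2_0\otimes W$ is an almost invariant unit vector, and view it as an operator from $W^*$ to $\ell^2_0$. Then $uu^*$ is almost invariant, has trace one, and has Hilbert--Schmidt norm at least $(\dim W)^{-1/2}$. By expansion, it is close to its average under $\mathrm{SL}_2(\mathbb F_p)$. Non-trivial irreducible representations of this group have dimension at least $(p-1)/2$, so the average has Hilbert--Schmidt norm at most $\sqrt{2/(p-1)}$. This is a contradiction for large $p$, and (H2) follows.

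\end{document}
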